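\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.8cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\renewcommand{\P}{\mathbb P}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\Omin}{\overline{\mathcal O}_{\min}(\mathfrak{so}_7)}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\End}{End}

\theoremstyle{plain}
\newtheorem{Thm}[subsection]{Theorem}
\newtheorem{Prop}[subsection]{Proposition}
\newtheorem{Lem}[subsection]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}
\numberwithin{equation}{section}

\title[Symplectic varieties smooth in codimension seven]{Irreducible symplectic varieties that are smooth in codimension seven}
\author{Claude}
\date{Autonomous unpublished manuscript}

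\begin{document}

\begin{abstract}
For every $n\geq 4$ we construct a $\Q$-factorial irreducible symplectic variety of dimension $2n$ whose smooth locus is simply connected and whose singular locus has codimension eight. It is not a deformation of a moduli space of sheaves. For $n=4$ its singularities are isolated, and not all of them are quotient singularities.
\end{abstract}

\maketitle

\section{Introduction}

Irreducible symplectic varieties are one of the three kinds of factors in the decomposition theorem for varieties with trivial canonical class \cite{HP}, and finding examples of them is a basic problem. To exclude contractions and finite quotients of known examples, one asks that they be $\Q$-factorial and terminal with simply connected smooth locus. The singular locus then has codimension at least four \cite{Nam01}. As no new smooth example has appeared since those of O'Grady, it is natural to ask how small the singular locus of a new example can be.

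Moduli spaces of sheaves on K3 surfaces, and their Albanese fibres for abelian surfaces, give singular examples of the required kind \cite{KLS,PR}. For a general polarisation and a Mukai vector $mw$, with $w$ primitive, $w^2>0$ and $m\geq2$, their singular locus has codimension $2(m-1)w^2-2$. Terminalisations of quotients have produced orbifolds of dimensions four and six \cite{FM,BGMM}, as well as a fourfold with non-quotient singularities \cite{DKPW}. Further examples of large dimension are constructed in \cite{LLX,Car}. To our knowledge, apart from deformations of the moduli spaces, no singular example of the required kind was known to be smooth in codimension six, and none of dimension greater than six was known to have isolated singularities. We prove that such examples exist.

\begin{Thm}\label{thm main}
Let $A$ be an abelian surface, let $n\geq4$, and let $Y$ be the reduced Hilbert scheme of $n$ points on the singular surface $A/{\pm1}$. Then $\pi_1(Y_\reg)\cong(\Z/2)^5$, and the associated quasi-\'etale cover $X\to Y$ has the following properties.
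\begin{enumerate}
\item $X$ is a $\Q$-factorial irreducible symplectic variety of dimension $2n$ with $b_2(X)=7$, and $X_\reg$ is simply connected.
\item The singular locus of $X$ has codimension $8$, and $X$ has non-quotient singularities.
\item If $n=4$, then $X$ has exactly $816$ singular points. At $256$ of them it is locally isomorphic to the minimal nilpotent orbit closure $\Omin$, and at the other $560$ to $\C^8/{\pm1}$.
\item Up to a positive rescaling of the variable, the Riemann--Roch polynomial of $X$ is
\[
P_n(x)=\binom{x+n+1}{n}+30\binom{x+n-1}{n}+\binom{x+n-3}{n}.
\]
It has exactly four non-real roots.
\end{enumerate}
\end{Thm}

By \cite{Nam01,Nam06}, $X$ is terminal and all its small deformations are locally trivial. The codimensions of the singular loci of the moduli spaces above are congruent to $2$ modulo $4$, so $X$ is not deformation equivalent to any of them. Jiang \cite{Jia} conjectured that the Riemann--Roch polynomial of a hyperk\"ahler manifold has only real roots. Part (4) shows that this can fail in the presence of singularities in codimension eight. We obtain no new smooth example, and we do not know whether the codimension can be increased further.

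The proof rests on the description of Hilbert schemes of Kleinian singularities as quiver varieties, due to Craw, Gammelgaard, Gyenge and Szendr\H{o}i \cite{CGGS}. It implies that, outside a subset of codimension eight, $Y$ is locally a product of a smooth germ with at most three surface nodes. The loops around any three nodes of $A/{\pm1}$ are independent in homology, so the cover removes all these singularities at once. The singularities that remain in codimension eight are identified using a shared orbit pair of Brylinski and Kostant \cite{BK}.

The closest earlier work is the hyper-Kummer construction of Floccari \cite{Flo} and Floccari--Fu \cite{FF}, which obtains a manifold of $\mathrm{K3}^{[3]}$-type from a quotient of a generalised Kummer sixfold by $(\Z/2)^5$. For $n=3$ our cover is smooth and reverses that construction. In general, $X$ is birational to a quotient of an abelian variety by the Weyl group of type $D_n$. For $n\geq4$ the corresponding linear quotient has no symplectic resolution \cite{GK}, and codimension eight is already visible in the symplectic leaves of its Calogero--Moser deformation \cite{BT}.

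\section{Preliminaries}

We work over $\C$. Germs and fundamental groups refer to the analytic topology.

\begin{definition}
A finite surjective morphism of normal varieties is \emph{quasi-\'etale} if it is \'etale in codimension one. Let $X$ be a normal projective variety with canonical singularities and with a symplectic form $\sigma$ on $X_\reg$. Following \cite{GKP}, we call $X$ \emph{irreducible symplectic} if, for every quasi-\'etale cover $X'\to X$, the algebra of holomorphic forms on $X'_\reg$ is generated by the pullback of $\sigma$. In this case $\chi(X,L)$ is a polynomial in the Beauville--Bogomolov square of the line bundle $L$, see \cite[\S5]{BL}. This is the \emph{Riemann--Roch polynomial} of $X$.
\end{definition}

The next two propositions describe the local models that we need. Both are assembled from known results. Set
\[
N_k=\{x\in\End(\C^{2k})\mid x^2=0\},
\]
with its reduced structure. This is a nilpotent orbit closure of type $A$, hence normal \cite{KP}, and it has dimension $2k^2$. For $k\geq1$ its singular locus consists of the matrices of rank less than $k$ and is irreducible of codimension two. Its smooth locus has fundamental group $\Z/2$ by \cite[Cor.~6.1.6]{CM}. Let $\widehat N_k\to N_k$ be the corresponding quasi-\'etale double cover.

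\begin{Prop}\label{prop orbits}
We have $\widehat N_1\cong\C^2$ and $\widehat N_2\cong\Omin$. The latter is singular exactly at its vertex and has simply connected smooth locus.
\end{Prop}

\begin{proof}
Clearly $N_1\cong\C^2/{\pm1}$. For the last sentence see \cite[\S2 and Prop.~4.2]{Bea}. The description of $\widehat N_2$ is contained in \cite{BK}, and we recall why it holds.

The eight-dimensional cone $\Omin\subset\Lambda^2\C^7$ consists of the bivectors of isotropic planes. Fix a unit vector $e$ and project to $\Lambda^2e^\perp=\mathfrak{so}_6\cong\mathfrak{sl}_4$. No isotropic plane contains $e$, so the projection is finite on this cone. A general point of the cone has the form $u\wedge(w+e)$, where $u,w\in e^\perp$ satisfy $u\neq0$, $(u,u)=(u,w)=0$ and $(w,w)=-1$. These points form a single $\mathrm{SO}_6$-orbit, and the fibre over $u\wedge w$ consists of the two points $u\wedge(w\pm e)$. The image of this orbit is invariant under scaling, so it is a nilpotent orbit of dimension eight. The only such orbit in $\mathfrak{sl}_4$ is $(N_2)_\reg$. Since $\Omin$ is normal, it is $\widehat N_2$.
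\end{proof}

\begin{Prop}\label{prop hilb}
Let $H_m=\Hilb^m(\C^2/{\pm1})_{\mathrm{red}}$, where $m\geq1$. Then $H_m$ is an irreducible normal variety of dimension $2m$ with symplectic singularities. There is a function $k\colon H_m\to\Z_{\geq0}$ such that the following hold.
\begin{enumerate}
\item The germ of $H_m$ at a point $z$ with $k(z)=k$ is isomorphic to $(\C^{2(m-k^2)}\times N_k,0)$. The set of such points is empty or irreducible of dimension $2(m-k^2)$.
\item Exactly one point of $H_4$ has $k=2$. It is a subscheme supported at the origin.
\item The subschemes supported at the origin form a subset of $H_m$ of dimension at most $2m-2$.
\end{enumerate}
\end{Prop}

\begin{proof}
Consider the graph with vertices $\infty,0,1$, with one edge between $\infty$ and $0$ and two edges between $0$ and $1$. Put $\theta=(-m,1,0)$. By \cite{CGGS}, see also \cite{CY}, the variety $H_m$ is isomorphic to the moduli space of $\theta$-semistable modules of dimension $(1,m,m)$ over the preprojective algebra of this graph. Moreover, it has a projective symplectic resolution. Every non-empty quiver variety is irreducible and normal with symplectic singularities, and its germ at a polystable module is the germ at the origin of the affine quiver variety of the Ext-quiver; see \cite[Thm.~1.2 and \S3]{BS} and \cite[\S4]{CB}.

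A stable summand of a polystable module that vanishes at $\infty$ also vanishes at $0$, so it is the simple module $S_1$ at the vertex $1$. Hence a point $z\in H_m$ is represented by $M\oplus S_1^{\oplus k}$, where $M$ is stable of dimension $\beta=(1,m,m-k)$. We set $k(z)=k$. For the symmetric Euler form we have
\[
(\beta,\beta)=2-2(m-k^2),\qquad(\beta,\dim S_1)=-2k.
\]
Thus the Ext-quiver has two vertices joined by $2k$ edges, with $m-k^2$ loops at the first vertex, and the dimension vector is $(1,k)$. Its affine quiver variety is
\[
\C^{2(m-k^2)}\times\{(a\colon\C^{2k}\to\C^k,\ b\colon\C^k\to\C^{2k})\mid ab=0\}/\!\!/\mathrm{GL}_k.
\]
The map $(a,b)\mapsto ba$ identifies the second factor with $N_k$. The points with a given value of $k$ are parametrised by the stable modules of dimension $\beta$. These form an open subset of a quiver variety, which has dimension $2-(\beta,\beta)$ if the subset is non-empty. This proves (1).

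The even and odd parts of $\C[x,y]/(x,y)^3$, framed by the element $1$, define a module of dimension $(1,4,2)$. A proper non-zero submodule vanishes at $\infty$ and meets the socle, which is even. So $\theta$ is positive on it, and the module is stable. By (1), there is therefore exactly one point of $H_4$ with $k=2$. It is the only point of embedding dimension $15$, so it is fixed by dilations and hence supported at the origin. This proves (2).

Assertion (3) is clear for $m=1$. A symplectic resolution of $H_m$ is also one of $\Sym^m(\C^2/{\pm1})$, and as such it is semismall \cite[Lem.~2.11]{Kal}. So the subset in question has dimension at most $m$, which suffices for $m\geq2$.
\end{proof}

\section{Proof of Theorem \ref{thm main}}

Put $S=A/{\pm1}$ and identify its sixteen nodes with the points of $A[2]$. Let $U=\Hilb^n(S_\reg)\subset Y$. For $y\in Y$ and $p\in A[2]$, let $y_p$ be the part of the subscheme $y$ supported at $p$, and let $m_p$ be its length. We regard $y_p$ as a point of $H_{m_p}$ and write $k_p=k(y_p)$, with $k_p=0$ if $m_p=0$. We call $(k_p)_{p\in A[2]}$ the \emph{type} of $y$.

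The germ $(Y,y)$ is the product of a smooth germ with the germs $(H_{m_p},y_p)$. By Proposition~\ref{prop hilb}, $Y$ is therefore an irreducible normal projective variety with canonical singularities, and $Y\setminus U$ has codimension at least two. In particular, $\pi_1(Y_\reg)=\pi_1(U)$, and the standard symplectic form of $U$ extends to a symplectic form on $Y_\reg$. The same proposition gives
\begin{equation}\label{eq type}
\dim\{y\in Y\mid y\text{ has type }(k_p)\}\leq 2n-2\sum_pk_p^2.
\end{equation}

\begin{Lem}\label{lem pi1}
Let $B$ be a connected complex surface and $m\geq2$. Sending a loop of $m$ distinct points to the $1$-cycle that they trace induces an isomorphism $\pi_1(\Hilb^m B)\cong H_1(B,\Z)$.
\end{Lem}

\begin{proof}
This is well known. The diagonals in $B^m$ have codimension two, so the locus of reduced subschemes has fundamental group $\pi_1(B)^m\rtimes\mathfrak S_m$. Its complement in $\Hilb^mB$ is an irreducible divisor whose meridian is a transposition. The quotient of $\pi_1(B)^m\rtimes\mathfrak S_m$ by the normal closure of a transposition is the abelianisation of $\pi_1(B)$.
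\end{proof}

Write $A=\C^2/\Lambda$. Then $\pi_1(S_\reg)$ is the group of transformations $z\mapsto\pm z+\lambda$ with $\lambda\in\Lambda$, and the loop around the node $\lambda/2$ is $z\mapsto-z+\lambda$. Consequently
\[
G:=\pi_1(Y_\reg)\cong H_1(S_\reg,\Z)\cong A[2]\times\Z/2\cong(\Z/2)^5,
\]
and the loop around the node $p$ has class $g_p=(p,1)$. For $I\subset A[2]$, let $R_I$ be the kernel of the homomorphism $(\Z/2)^I\to G$ that sends the $p$-th basis vector to $g_p$. Its elements correspond to the subsets of $I$ of even cardinality and sum zero. Hence $R_I=0$ if $|I|\leq3$. If $|I|=4$, then $R_I\neq0$ exactly when $I$ is an affine plane in $A[2]\cong\mathbb F_2^4$, and in that case $R_I$ is generated by $(1,1,1,1)$.

Let $X\to Y$ be the normalisation of $Y$ in the universal cover of $Y_\reg$. This is a quasi-\'etale Galois cover with group $G$.

\begin{Lem}\label{lem local}
Let $y\in Y$ have type $(k_p)$, and put $I=\{p\mid k_p\geq1\}$. Then $y$ has $2^{5-|I|}\,|R_I|$ preimages in $X$. At each of them, $X$ is isomorphic to the germ at the origin of
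\[
\C^{2n-2\sum k_p^2}\times\Bigl(\prod_{p\in I}\widehat N_{k_p}\Bigr)\Big/R_I.
\]
\end{Lem}

\begin{proof}
We first consider $H_m$. The subschemes that meet the origin have codimension at least two, so Lemma~\ref{lem pi1} gives
\[
\pi_1((H_m)_\reg)\cong H_1((\C^2\setminus0)/{\pm1},\Z)\cong\Z/2.
\]
This also holds for $m=1$. Let $\widehat H_m\to H_m$ be the associated quasi-\'etale double cover. The points with a single preimage form a closed set, namely the image of the fixed locus of the covering involution. This set contains the reduced subschemes that meet the origin. By Proposition~\ref{prop hilb}(1), these are dense in the irreducible set $\{k=1\}$. That set is in turn dense in the singular locus of $H_m$, because the singular locus has pure codimension two and $\{k\geq2\}$ has codimension at least eight. So every singular point of $H_m$ has a single preimage. Equivalently, at every point with $k\geq1$ the local fundamental group $\pi_1((N_k)_\reg)\cong\Z/2$ maps isomorphically onto $\pi_1((H_m)_\reg)$.

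Now choose a product neighbourhood $V$ of $y$ with conical factors, so that $\pi_1(V_\reg)\cong(\Z/2)^I$. By the previous paragraph, the $p$-th generator is represented by a loop of subschemes that traces the non-trivial homology class of a punctured neighbourhood of $p$ in $S$. Its image in $G$ is therefore $g_p$. It follows that the preimage of $V_\reg$ in $X$ has $2^{5-|I|}|R_I|$ components, each of which is the covering space associated with $R_I$. A normal finite cover of $V$ is determined by its restriction to $V_\reg$, and the lemma follows.
\end{proof}

If $\sum k_p^2\leq3$, then all $k_p\leq1$ and $R_I=0$, so $X$ is smooth over $y$. By \eqref{eq type}, the singular locus of $X$ has codimension at least eight. If $\sum k_p^2=4$, then Lemma~\ref{lem local} and Proposition~\ref{prop orbits} show that $X$ is singular over $y$ in exactly two cases.
\begin{itemize}
\item The set $I$ consists of one node $p$, and $k_p=2$. Then $y$ has $16$ preimages, with germ $\C^{2n-8}\times\Omin$.
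\item The set $I$ is an affine plane. Then $y$ has $4$ preimages, with germ $\C^{2n-8}\times\C^8/{\pm1}$.
\end{itemize}
The first case occurs for all $n\geq4$: take the subscheme of Proposition~\ref{prop hilb}(2) at $p$ and add $n-4$ general points. So the codimension is exactly eight. The germ in this case is singular and has simply connected smooth locus, so it is not a quotient singularity. This proves part (2) of the theorem.

For $n=4$ we always have $\sum k_p^2\leq4$. Each of the $16$ nodes gives exactly one point $y$ of the first kind, and each of the $140$ affine planes gives exactly one of the second kind. They account for $16\cdot16=256$ and $140\cdot4=560$ singular points of $X$, respectively. This proves part (3).

For the global assertions we use a birational model. The map $A\to S$, $a\mapsto[2a]$, is Galois with group $G$, and over $S_\reg$ it is the maximal abelian \'etale cover. Its $n$-th power induces a Galois cover $A^n\to\Sym^nS$ with group $G^n\rtimes\mathfrak S_n$. Put
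\[
\Gamma=\Bigl\{(g_1,\dots,g_n)\in G^n\ \Big|\ \sum g_i=0\Bigr\}\rtimes\mathfrak S_n.
\]
By Lemma~\ref{lem pi1}, $A^n/\Gamma$ is the normalisation of $\Sym^nS$ in the function field of $X$. The Hilbert--Chow morphism therefore lifts to a birational morphism
\begin{equation}\label{eq model}
X\longrightarrow A^n/\Gamma.
\end{equation}
Let $T\subset A^n$ be the preimage of the locus of $n$ distinct points of $S_\reg$. Its complement has codimension two, $\Gamma$ acts freely on it, and \eqref{eq model} is an isomorphism over $T/\Gamma$. The linear parts of the elements of $\Gamma$ form the Weyl group $W$ of type $D_n$, generated by the permutations and the even sign changes of the $n$ factors.

\begin{Lem}
The variety $X$ is irreducible symplectic, and $X_\reg$ is simply connected.
\end{Lem}

\begin{proof}
The symplectic form of $Y_\reg$ induces a symplectic form $\sigma$ on $X_\reg$. As a quasi-\'etale cover of $Y$, the variety $X$ has canonical singularities. Its smooth locus contains the universal cover of $Y_\reg$ as a Zariski open subset, so it is simply connected. By purity of the branch locus, $X$ has no non-trivial quasi-\'etale covers.

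A holomorphic form on $X_\reg$ pulls back to $T$ and extends to a $W$-invariant form on $A^n$. Let $z_i,w_i$ be linear coordinates on the $i$-th factor. A monomial $dz_J\wedge dw_K$ is invariant under the even sign changes only if $J=K$, or if $J$ and $K$ partition $\{1,\dots,n\}$. In the second case one of the two sets contains two elements. Their transposition changes the sign of the monomial, so its average over $\mathfrak S_n$ vanishes. In the first case the average is a multiple of a power of $\sum dz_i\wedge dw_i$. Thus $\sigma$ generates the algebra of holomorphic forms on $X_\reg$.
\end{proof}

\begin{Lem}
We have $b_2(X)=7$, and $X$ is $\Q$-factorial.
\end{Lem}

\begin{proof}
Let $\widetilde U\subset X_\reg$ be the preimage of $U$. Its complement has codimension at least two, so $H^2(X_\reg,\Q)=H^2(\widetilde U,\Q)$. The complement of $T/\Gamma$ in $\widetilde U$ is the preimage of the divisor of non-reduced subschemes. It is irreducible: a general non-reduced subscheme contains a simple point, and the loops obtained by moving that point generate $G$. Moreover,
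\[
H^2(T/\Gamma,\Q)=H^2(A^n,\Q)^W\cong H^2(A,\Q)
\]
has dimension six. The Gysin sequence now gives $b_2(X_\reg)\leq7$.

On the other hand, $H^2(A^n/\Gamma,\Q)$ contributes six independent classes to $H^2(X,\Q)$. An ample class is independent of them, because \eqref{eq model} contracts curves. So $b_2(X)\geq7$.

Let $\rho\colon X'\to X$ be a projective resolution that is an isomorphism over $X_\reg$. Since $X$ has rational singularities, $\rho^*$ is injective on $H^2$. If a class on $X$ vanishes on $X_\reg$, then its pullback is a $\rho$-numerically trivial combination of exceptional divisors, and so it is zero by the negativity lemma. Hence $H^2(X,\Q)\to H^2(X_\reg,\Q)$ is injective. By the two inequalities it is an isomorphism of seven-dimensional spaces.

It follows that $H^2(X',\Q)$ is spanned by $\rho^*H^2(X,\Q)$ and the exceptional divisors. For a projective variety with rational singularities, this implies $\Q$-factoriality \cite[Props.~12.1.4 and 12.1.6]{KM}.
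\end{proof}

This proves part (1). For part (4), let $D$ be an ample line bundle on $S$, and put $x=D^2/2$. Let $L$ be its pullback under $a\mapsto[2a]$, with the natural $G$-linearisation. The bundle $D^{\boxtimes n}$ descends to $\Sym^nS$ and pulls back to a nef and big line bundle $D_n$ on $X$.

\begin{Lem}
We have $\chi(X,D_n)=P_n(x)$.
\end{Lem}

\begin{proof}
Decompose $H^0(A,L)=\bigoplus_\psi V_\psi$ according to the characters $\psi$ of $G$. By Kawamata--Viehweg vanishing and \eqref{eq model},
\[
\chi(X,D_n)=h^0(X,D_n)=\dim\bigl(H^0(A,L)^{\otimes n}\bigr)^\Gamma=\sum_\psi\dim\Sym^nV_\psi.
\]
We compute the traces of $G$ on $H^0(A,L)$ by the holomorphic Lefschetz formula. The identity has trace $L^2/2=32x$, and the non-trivial translations have trace zero. Each $g_p$ has sixteen fixed points, at which it acts by $-1$ on the tangent space and trivially on $L$, so it has trace $4$. Therefore
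\[
\dim V_\psi=x+\frac18\sum_{p\in A[2]}\psi(g_p).
\]
This equals $x+2$ for the trivial character, $x-2$ for the other character that is trivial on $A[2]$, and $x$ for the remaining thirty characters.
\end{proof}

Replacing $D$ by its powers multiplies $x$ and the Beauville--Bogomolov square of $D_n$ by the same factors. So $P_n$ is the Riemann--Roch polynomial, up to a positive rescaling of the variable. With $t=2x+n-1$, expanding the three binomial coefficients gives
\[
n!\,P_n(x)=\Bigl(2t^4-(3n^2-15n+20)\,t^2+(n-1)(n-2)(n-3)(2n-3)\Bigr)\prod_{j=2}^{n-3}(x+j).
\]
As a quadratic polynomial in $t^2$, the first factor has discriminant
\[
-n^2(7n+5)(n-5)-240n+256.
\]
This equals $-176$ for $n=4$, and it is negative for $n\geq5$. So the first factor has no real root, and the proof of Theorem~\ref{thm main} is complete.

\begin{thebibliography}{DKPW}

\bibitem[BL]{BL} B.~Bakker and C.~Lehn, \emph{The global moduli theory of symplectic varieties}, J. Reine Angew. Math. \textbf{790} (2022).

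\bibitem[Bea]{Bea} A.~Beauville, \emph{Symplectic singularities}, Invent. Math. \textbf{139} (2000).

\bibitem[BS]{BS} G.~Bellamy and T.~Schedler, \emph{Symplectic resolutions of quiver varieties}, Selecta Math. \textbf{27} (2021).

\bibitem[BT]{BT} G.~Bellamy and U.~Thiel, \emph{Cuspidal Calogero--Moser and Lusztig families for Coxeter groups}, J. Algebra \textbf{462} (2016).

\bibitem[BGMM]{BGMM} V.~Bertini, A.~Grossi, M.~Mauri and E.~Mazzon, \emph{Terminalizations of quotients of compact hyperk\"ahler manifolds by induced symplectic automorphisms}, arXiv:2401.13632.

\bibitem[BK]{BK} R.~Brylinski and B.~Kostant, \emph{Nilpotent orbits, normality, and Hamiltonian group actions}, J. Amer. Math. Soc. \textbf{7} (1994).

\bibitem[Car]{Car} R.~Carini, \emph{Irreducible symplectic varieties via K3-del Pezzo double covers}, arXiv:2606.18357.

\bibitem[CM]{CM} D.~Collingwood and W.~McGovern, \emph{Nilpotent orbits in semisimple Lie algebras}, Van Nostrand Reinhold, 1993.

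\bibitem[CGGS]{CGGS} A.~Craw, S.~Gammelgaard, \'A.~Gyenge and B.~Szendr\H{o}i, \emph{Punctual Hilbert schemes for Kleinian singularities as quiver varieties}, Algebr. Geom. \textbf{8} (2021).

\bibitem[CY]{CY} A.~Craw and R.~Yamagishi, \emph{The Le Bruyn--Procesi theorem and Hilbert schemes}, preprint, 2023.

\bibitem[CB]{CB} W.~Crawley-Boevey, \emph{Normality of Marsden--Weinstein reductions for representations of quivers}, Math. Ann. \textbf{325} (2003).

\bibitem[DKPW]{DKPW} M.~Donten-Bury, G.~Kapustka, B.~Piroddi and T.~Wawak, \emph{A symplectic fourfold}, arXiv:2604.06851.

\bibitem[Flo]{Flo} S.~Floccari, \emph{Sixfolds of generalized Kummer type and K3 surfaces}, Compos. Math. \textbf{160} (2024).

\bibitem[FF]{FF} S.~Floccari and L.~Fu, \emph{The hyper-Kummer construction}, arXiv:2607.07528.

\bibitem[FM]{FM} L.~Fu and G.~Menet, \emph{On the Betti numbers of compact holomorphic symplectic orbifolds of dimension four}, Math. Z. \textbf{299} (2021).

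\bibitem[GK]{GK} V.~Ginzburg and D.~Kaledin, \emph{Poisson deformations of symplectic quotient singularities}, Adv. Math. \textbf{186} (2004).

\bibitem[GKP]{GKP} D.~Greb, S.~Kebekus and T.~Peternell, \emph{Singular spaces with trivial canonical class}, Adv. Stud. Pure Math. \textbf{70} (2016).

\bibitem[HP]{HP} A.~H\"oring and T.~Peternell, \emph{Algebraic integrability of foliations with numerically trivial canonical bundle}, Invent. Math. \textbf{216} (2019).

\bibitem[Jia]{Jia} C.~Jiang, \emph{Positivity of Riemann--Roch polynomials and Todd classes of hyperk\"ahler manifolds}, J. Algebraic Geom. \textbf{32} (2023).

\bibitem[Kal]{Kal} D.~Kaledin, \emph{Symplectic singularities from the Poisson point of view}, J. Reine Angew. Math. \textbf{600} (2006).

\bibitem[KLS]{KLS} D.~Kaledin, M.~Lehn and C.~Sorger, \emph{Singular symplectic moduli spaces}, Invent. Math. \textbf{164} (2006).

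\bibitem[KM]{KM} J.~Koll\'ar and S.~Mori, \emph{Classification of three-dimensional flips}, J. Amer. Math. Soc. \textbf{5} (1992).

\bibitem[KP]{KP} H.~Kraft and C.~Procesi, \emph{Closures of conjugacy classes of matrices are normal}, Invent. Math. \textbf{53} (1979).

\bibitem[LLX]{LLX} Y.~Liu, Z.~Liu and C.~Xu, \emph{Irreducible symplectic varieties with a large second Betti number}, arXiv:2410.01566.

\bibitem[Na1]{Nam01} Y.~Namikawa, \emph{A note on symplectic singularities}, arXiv:math/0101028.

\bibitem[Na2]{Nam06} Y.~Namikawa, \emph{On deformations of $\Q$-factorial symplectic varieties}, J. Reine Angew. Math. \textbf{599} (2006).

\bibitem[PR]{PR} A.~Perego and A.~Rapagnetta, \emph{Irreducible symplectic varieties from moduli spaces of sheaves on K3 and Abelian surfaces}, Algebr. Geom. \textbf{10} (2023).

\end{thebibliography}

\end{document}
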